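\documentclass[12pt,a4paper,leqno]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\swapnumbers
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{propo}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\dt}{\,dt}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\sca}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Symmetric action-minimizers and the uniqueness and stability
of the distant retrograde orbits of Hill's lunar problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1969 H\'enon found numerically that the retrograde satellite orbits
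of Hill's lunar problem continue to arbitrarily large distance from the
planet and never lose their linear stability. We prove this, without
computer assistance, by equivariant minimization in the rotating frame.
First we show that every energy level carries exactly one simple doubly
symmetric retrograde orbit, that it is the only symmetric
action-minimizer of its period, and that these orbits form a single
analytic family. Next, using the coordinates of the orbit itself as
variations, we show that each of them is elliptic, both in the plane and
in the vertical direction. Finally we prove that, with at most finitely
many exceptions, they are orbitally stable for the non-linear planar
flow.

\vspace{12pt}\noindent
\emph{MSC Subj. Class}: 70F07; Secondary 70G75, 70H14, 37J25, 34B30.
\end{abstract}

\section{Introduction}\label{sec:intro}

Since \cite{CM,FT}, many periodic solutions in celestial mechanics have
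been found by minimizing the action over symmetric loops. As a rule the
method does not tell whether the minimizer is unique, how it depends on
parameters, or whether it is stable. In \cite{F} Ferrario studied
equivariant minimizers for three bodies in a rotating frame, and tested
planar orbits with a vertical variation built from their own horizontal
coordinates. Here we bring these two devices to a problem not considered
in \cite{F}, where they lead to an answer to all three questions.

Hill's problem \cite{Hill} describes a massless satellite of a planet
which circles a remote sun. With $q=x+iy$ in the plane of the primaries
and $z$ orthogonal to it, the equations in the rotating frame are
\begin{equation}\label{eq:hill}
\ddot q=2i\dot q+3x-\frac{q}{\varrho^{3}},\qquad
\ddot z=-z-\frac{z}{\varrho^{3}},\qquad \varrho^2=|q|^2+z^2 .
\end{equation}
We have reversed the customary $y$-axis, so that retrograde motion is
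counterclockwise. Planar solutions conserve the energy
$E=\frac12|\dot q|^2-\frac32x^2-|q|^{-1}$. Below the critical value
$E_c=-\frac12 3^{4/3}$ this confines a satellite to a neighbourhood of
the planet; above $E_c$ it does not. Nevertheless H\'enon's computations
\cite{H5,H6,Hv} indicate that the retrograde orbits, his family $f$,
continue through all energies and remain linearly stable, horizontally
and vertically, so that there is no outer limit for retrograde
satellites. The large members of the family are the \emph{distant
retrograde orbits} of astrodynamics.

The rigorous results known to us cover only parts of this picture.
Birkhoff's shooting argument gives at least one retrograde orbit for
$E<E_c$ (see \cite{Bi} and \cite[\S8.3]{FvK}), and Liu and Salom\~ao
\cite{LS} carry it slightly past $E_c$. At very low energy perturbation
theory applies: see Conley \cite{Co} and Kummer \cite{Ku} for the
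restricted three-body problem, and Aydin \cite{Ay} for Hill's problem.
At very high energy the libration about the orbit has been described by
averaging \cite{Be}. Arioli, Gazzola and Terracini \cite{AGT} obtain
retrograde satellite orbits as constrained minima of the action.
Frauenfelder and Moreno \cite{FM} show that a doubly symmetric orbit is
never negative hyperbolic, which leaves positive hyperbolicity possible.
For the restricted problem, Joung and van Koert \cite{JvK} point out that
uniqueness and non-degeneracy of the retrograde orbit are unknown outside
the perturbative regime, and treat a thin range of subcritical energies
by validated numerics. Our purpose is to prove H\'enon's picture for the
whole family.

Let us first fix the terms. A \emph{retrograde orbit} is a collisionless
planar solution of period $T$ which is injective on $\R/T\mathbb Z$, has
winding number $+1$ about the origin, and satisfies
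\begin{equation}\label{eq:sym}
q(-t)=\overline{q(t)},\qquad q(t+T/2)=-q(t).
\end{equation}
We do not distinguish $q$ from its time-shift $-q$. A periodic orbit is
\emph{orbitally stable} if, for every neighbourhood of it in phase space,
all solutions starting close enough to the orbit, with any energy, stay
in that neighbourhood for all time.

\begin{theorem}\label{theo:1}
For every $E\in\R$ there is exactly one retrograde orbit $q_E$ of energy
$E$. Moreover:
\begin{enumerate}
\item $q_E$ depends analytically on $E$, and its period $T$ is an
increasing diffeomorphism of $\R$ onto $(0,2\pi)$.
\item $q_E$ is the only minimizer of the action among the spatial loops
$(q,z)$ of period $T$ which satisfy \eqref{eq:sym} and $z(t+T/2)=-z(t)$.
\end{enumerate}
\end{theorem}

The second theorem concerns stability.

\begin{theorem}\label{theo:2}
Let $q_E$ be as in theorem \ref{theo:1}.
\begin{enumerate}
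\item For every $E\in\R$ the orbit $q_E$ is non-degenerate and linearly
stable in space: the linearized return map in its energy level is
conjugate to the direct sum of two plane rotations, neither of which is
the identity.
\item For all but finitely many $E\in\R$ the orbit $q_E$ is orbitally
stable in the planar problem. In particular this holds for all large $E$,
where $\min|q_E|\sim\sqrt{2E}$.
\end{enumerate}
\end{theorem}

Section \ref{sec:prelim} sets up the variational problem. In section
\ref{sec:min} we show that each period in $(0,2\pi)$ carries exactly one
retrograde orbit, and in section \ref{sec:shape} we prove a few
inequalities which hold along all of them. Section \ref{sec:vertical}
contains a criterion for ellipticity, and applies it to the vertical
variation with $x$ and $y$ as test functions. Section \ref{sec:normal}
does the same for the normal variation in the plane, and completes the
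proof of theorem \ref{theo:1}. Theorem \ref{theo:2} is proved in section
\ref{sec:main}, and section \ref{sec:remarks} collects some remarks.

Several tools are borrowed. The convexity of the potential in the squared
distances was used to identify relative equilibria as minimizers in
\cite{BT,CF}; see also \cite{eight} for a recent uniqueness theorem for
the figure eight. The identities which write a quadratic form as a sum of
squares are of the classical Jacobi--Picone type, and \ref{lem:sturm} is
a form of the classical description of the first stability zone
\cite{MW}. The reduction to a scalar normal equation goes back to Hill.
The two expansions in section \ref{sec:main} are in the tradition of
\cite{Co,Ku,Be}; we carry them out because we need the twist. The main
new steps are \ref{lem:picone}, the inequalities of section
\ref{sec:shape} and the test functions of section \ref{sec:normal}.

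\section{Preliminaries}\label{sec:prelim}

We write $\sca{\cdot}{\cdot}$ for the real scalar product of $\CC$, and
put $r=|q|$, $\Omega=\frac32x^2+r^{-1}$ and $\tau=T/4$. Integrals without
limits are over $[0,\tau]$. The Lagrangian of \eqref{eq:hill} is
\[
\tfrac12|\dot q|^2-(x\dot y-y\dot x)+\tfrac32x^2
+\tfrac12(\dot z^2-z^2)+\varrho^{-1}.
\]
The planar loops satisfying \eqref{eq:sym} are those fixed by a symmetry
group $G$ of order four. By restriction to $[0,\tau]$ they are identified
with
\[
\Lambda^G=\{\zeta=\xi+i\eta\in H^1([0,\tau],\CC)\ :\
\eta(0)=\xi(\tau)=0\},
\]
and their action is four times
$\A_\tau(\zeta)=\frac12Q(\zeta)+\int|\zeta|^{-1}\dt$, where
\begin{equation}\label{eq:Q}
Q(\zeta)=\int\bigl(\dot\xi^2+\dot\eta^2-4\xi\dot\eta+3\xi^2\bigr)\dt
=\int\bigl(\dot\xi^2-\xi^2+(\dot\eta-2\xi)^2\bigr)\dt .
\end{equation}
Since $\int\xi^2\le(2\tau/\pi)^2\int\dot\xi^2$, there is an absolute
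constant $c>0$ such that
\begin{equation}\label{eq:coercive}
Q(\zeta)\ge c\,(\pi/2-\tau)\int|\dot\zeta|^2\dt
\qquad(0<\tau<\pi/2).
\end{equation}

Put $u=-\dot x$, $v=\dot y$ and $p=v-2x$. Symmetric planar solutions
correspond, by reflection in the two axes, to the solutions on $[0,\tau]$
of
\begin{equation}\label{eq:sys}
\begin{gathered}
\dot u=(W-3)x+2v=(W+1)x+2p,\qquad \dot v=-Wy-2u,\qquad \dot p=-Wy,\\
y(0)=u(0)=0,\qquad x(\tau)=v(\tau)=0,
\end{gathered}
\end{equation}
with $W=r^{-3}$. In the next lemma $W$ is arbitrary.

\begin{lemma}\label{lem:signs}
Let $W>0$ be continuous on $[0,\tau]$, and let $q\not\equiv0$ solve
\eqref{eq:sys} with $x,y\ge0$. Then $x>0$ on $[0,\tau)$ and $y>0$ on
$(0,\tau]$. The ratios
\[
\alpha=u/y,\qquad \beta=v/x
\]
extend continuously to $[0,\tau]$, where $\alpha>\frac12$ and $\beta>2$.
Moreover $\min r\ge c_\tau\max r$, with $c_\tau>0$ depending only on
$\tau$.
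\end{lemma}
\begin{proof}
From \eqref{eq:sys} we get in turn $p\ge0$, $\dot u\ge0$, $u\ge0$,
$v\ge2x$ and $\dot v\le0$. Hence $x$ is concave and non-increasing, $y$
is concave and non-decreasing, and
\[
x(t)\ge x(0)(1-t/\tau),\qquad y(t)\ge y(\tau)\,t/\tau .
\]
Also $\ddt(2u-y)=2Wx+3p$, so that $2u\ge y$. Integrating $v\ge2x$ and
$2u\ge y$ gives $y(\tau)\ge\tau x(0)$ and $x(0)\ge\tau y(\tau)/4$. Thus
$x(0)$ and $y(\tau)$ are positive and comparable, which proves the claims
on $x$, $y$ and $r$. It follows that $p>0$ on $[0,\tau)$ and $2u>y$ on
$(0,\tau]$. At the remaining endpoints l'H\^opital's rule gives
$\beta(\tau)-2=Wy/u>0$ and $2\alpha(0)-1=(2Wx+3p)/v>0$.
\end{proof}

\begin{lemma}\label{lem:arcs}
The retrograde orbits of period $4\tau$ correspond to the collisionless
solutions of \eqref{eq:sys} with $W=r^{-3}$ and $x,y\ge0$. They can exist
only if $\tau<\pi/2$.
\end{lemma}
\begin{proof}
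Let $q$ be a retrograde orbit; replacing $q$ by $-q$ we may assume
$x(0)>0$. If $y(t)=0$ then $q(-t)=q(t)$, and if $x(t)=0$ then
$q(2\tau-t)=q(t)$. By injectivity neither $x$ nor $y$ vanishes in
$(0,\tau)$, and the winding number forces $y>0$ there. Conversely, by
\ref{lem:signs} a solution with $x,y\ge0$ is a strictly monotone arc
crossing the first quadrant, and its reflections form a retrograde orbit.
Finally, integrating $-\ddot x-x=Wx+2p$ against $\cos\nu t$, with
$\nu=\pi/(2\tau)$, gives $(\nu^2-1)\int x\cos\nu t\dt>0$.
\end{proof}

\section{Equivariant minimizers}\label{sec:min}

\begin{propo}\label{propo:exist}
For every $\tau\in(0,\pi/2)$ there is a retrograde orbit of period
$4\tau$.
\end{propo}
\begin{proof}
For $r\le\varepsilon$ replace $1/r$ by
$(3\varepsilon^2-r^2)/(2\varepsilon^3)$. The new potential is of class
$C^1$, positive, decreasing in $r$ and not larger than $1/r$. By
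\eqref{eq:coercive} the modified action has a minimizer $q\in\Lambda^G$,
and the minimum is at most a constant $C$ independent of $\varepsilon$.
Replacing $(x,y)$ by $(|x|,\int_0^t|\dot y|)$ neither increases $Q$ nor
decreases $r$, so we may assume $x,y\ge0$. The Euler--Lagrange equations
and the natural boundary conditions give \eqref{eq:sys} with
$W=\max(r,\varepsilon)^{-3}$. If $\varepsilon<\tau/C$, the bound on the
action implies $\max r\ge\tau/C$. Then $\min r\ge c_\tau\tau/C$ by
\ref{lem:signs}. For small $\varepsilon$ we thus have $W=r^{-3}$, and
\ref{lem:arcs} applies.
\end{proof}

From now on $q$ denotes a retrograde orbit with $x(0)>0$, and $W=r^{-3}$.
The zeros of $x$ and $y$ are simple, so $\alpha$ and $\beta$ are analytic
on $[0,\tau]$.

\begin{lemma}\label{lem:picone}
The form $Q_W(\zeta)=Q(\zeta)-\int W|\zeta|^2\dt$ is non-negative on
$\Lambda^G$, and vanishes only on the real multiples of $q$.
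\end{lemma}
\begin{proof}
We claim that
\[
Q_W(\zeta)=\int\Bigl[\Bigl(\dot\xi+\frac ux\,\xi\Bigr)^2
+\frac pv\Bigl(\dot\eta-\frac vy\,\eta\Bigr)^2
+\frac2\beta\,(\dot\eta-\beta\xi)^2\Bigr]\dt .
\]
By \eqref{eq:sys} the first two terms equal
\[
\dot\xi^2-(W-3+2\beta)\xi^2+\ddt\frac{u\xi^2}{x}
\qquad\text{and}\qquad
\Bigl(1-\frac2\beta\Bigr)\dot\eta^2-W\eta^2-\ddt\frac{p\eta^2}{y}.
\]
Adding the third gives the integrand of $Q_W$, up to the two derivatives.
These contribute nothing, because $u(0)=p(\tau)=0$, $\eta^2=o(t)$ and
$\xi^2=o(\tau-t)$. If $Q_W(\zeta)=0$, the first two squares give
$\xi=c_1x$ and $\eta=c_2y$, and the third gives $c_1=c_2$.
\end{proof}

\begin{propo}\label{propo:unique}
The only minimizers of $\A_\tau$ are $\pm q$. Hence for each
$T\in(0,2\pi)$ there is exactly one retrograde orbit of period $T$. It
depends analytically on $T$.
\end{propo}
\begin{proof}
The function $s\mapsto s^{-1/2}$ is strictly convex, so for every
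$\varrho\ge0$
\begin{equation}\label{eq:tangent}
\varrho^{-1}\ge r^{-1}-\tfrac12W(\varrho^2-r^2),
\end{equation}
with equality only if $\varrho=r$. Since $Q_W(q)=0$, this gives
$\A_\tau(\zeta)-\A_\tau(q)\ge\frac12Q_W(\zeta)\ge0$. If the two actions
are equal then $\zeta\in\R q$ and $|\zeta|=r$, that is, $\zeta=\pm q$.

The Hessian of $\A_\tau$ at $q$ is
$Q_W(\zeta)+3\int Wr^{-2}\sca q\zeta^2\dt$, which by \ref{lem:picone} is
positive for $\zeta\ne0$. So no non-zero solution of the linearized
equation satisfies the boundary conditions in \eqref{eq:sys}, and the
analytic shooting map $(x(0),v(0))\mapsto(x(\tau),v(\tau))$ has
invertible derivative. By the implicit function theorem $q$ continues
analytically in $\tau$. The conditions $x,y\ge0$ persist, since $v(0)>0$
and $u(\tau)>0$.
\end{proof}

\begin{lemma}\label{lem:range}
The energy $E(T)$ of this orbit is unbounded below as $T\to0$, and
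unbounded above as $T\to2\pi$.
\end{lemma}
\begin{proof}
Let $A(\tau)=\min\A_\tau$. Rescaling time to $[0,1]$ and differentiating
at the critical point, we find
$A'(\tau)=\tau^{-1}\int(\Omega-\frac12|\dot q|^2)\dt=-E$. Put
$\nu=\pi/(2\tau)$. The paths $\tau^{2/3}e^{i\nu t}$ show that $A\to0$ as
$\tau\to0$. The paths $R(\cos\nu t+2i\nu^{-1}\sin\nu t)$, with $R$ large,
have $Q=R^2(\nu^2-1)\tau/2$ and show that $A\to0$ as $\tau\to\pi/2$. On
the other hand $\max|\zeta|^2\le\tau\int|\dot\zeta|^2$ on $\Lambda^G$, so
by \eqref{eq:coercive}
\[
A(\tau)\ge\min_{R>0}\Bigl(\frac{c(\pi/2-\tau)}{2\tau}R^2+\frac\tau R\Bigr)
=c'\bigl(\tau(\pi/2-\tau)\bigr)^{1/3}
\]
with $c'>0$. The mean value theorem gives the claim.
\end{proof}

\section{The shape of the orbit}\label{sec:shape}

Put $\delta=\beta-\alpha$, $V=|\dot q|>0$ and
\[
D=\sca q{\dot q}=\delta xy,\qquad
J=xv+yu=\beta x^2+\alpha y^2 .
\]
Thus $V^2=\beta^2x^2+\alpha^2y^2$ and $D^2+J^2=r^2V^2$. From
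\eqref{eq:sys} we obtain
\begin{equation}\label{eq:der}
\begin{gathered}
\dot J=2D-3xy=-(3-2\delta)xy,\qquad V\dot V=-3xu-WD,\\
\dot D=V^2-2J+3x^2-Wr^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:delta}
On $[0,\tau]$ we have $0<\delta<\frac32$.
\end{lemma}
\begin{proof}
Let $f=xy$. By \eqref{eq:der} and \eqref{eq:sys},
\[
\ddot D=-(W+4)D-6(2\alpha-1)f,\qquad
\ddot f=-(2W-3+2\alpha+2\beta+2\alpha\beta)f .
\]
Since $D=\delta f$, it follows that
\[
\ddt(f^2\dot\delta)=f^2\bigl[B\delta-6(2\alpha-1)\bigr],\qquad
B=W+2\alpha\beta+2\alpha+2\beta-7 .
\]
As $\beta>2$, we have $B>3(2\alpha-1)>0$, so the bracket is negative
wherever $\delta\le0$. Where $\delta\ge\frac32$, the inequalities
$2\alpha\beta>4\alpha$ and $2\beta\ge2\alpha+3$ give $B>4(2\alpha-1)$, so
the bracket is positive.

Let $\delta$ attain its minimum at $t_0\in[0,\tau]$. Then $f^2\dot\delta$
vanishes at $t_0$, whether or not this is an endpoint. If
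$\delta(t_0)\le0$, then $f^2\dot\delta$ is strictly decreasing near
$t_0$. This makes $t_0$ a strict local maximum of $\delta$ on $[0,\tau]$,
which is absurd. In the same way the maximum of $\delta$ is less than
$\frac32$.
\end{proof}

\begin{lemma}\label{lem:ineq}
The following inequalities hold on $[0,\tau]$:
\begin{enumerate}
\item[(i)] $Wr^2\le(\beta-2)J$;
\item[(ii)] $\max(\beta-2)\le4\min(\beta-2)$;
\item[(iii)] $\int Wx^2\dt\le\int Wy^2\dt$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \ref{lem:delta} and \eqref{eq:der}, $r$ increases and $J$ decreases.
We have $\ddt(x/r)=-WyJ$, so
\[
\frac{x(t)}{r(t)}=\int_t^\tau WyJ\dt,\qquad p(t)=\int_t^\tau Wy\dt .
\]
Hence $J(\tau)p\le x/r\le Jp$. Since $p=(\beta-2)x$, this reads
\[
\frac1{rJ}\le\beta-2\le\frac1{rJ(\tau)},
\]
and the first inequality is (i). Next,
\[
\ddt(4x^2+y^2)=2(\delta-3\alpha)xy\le0,\qquad
\ddt(J-x^2)=(2\beta-3)xy\ge0 .
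\]
So $r(\tau)\le2r(0)$ and $J(\tau)\ge J(0)-x(0)^2\ge J(0)/2$, which gives
(ii). Finally, in terms of the polar angle $\theta$,
\[
\int W(x^2-y^2)\dt=\int_0^{\pi/2}\frac rJ\cos2\theta\,d\theta\le0,
\]
because $r/J$ increases with $\theta$.
\end{proof}

\section{The vertical variation}\label{sec:vertical}

Consider an operator $\LL N=-\ddt(\rho\dot N)+\sigma N$, whose
coefficients $\rho>0$ and $\sigma$ are smooth, even and $2\tau$-periodic.
We call $\LL$ \emph{elliptic} if the shift by $2\tau$, acting on the
solutions of $\LL N=0$, has trace in $(-2,2)$. Its eigenvalues are then
$e^{\pm i\vartheta}$ with $0<\vartheta<\pi$.

\begin{lemma}\label{lem:sturm}
The operator $\LL$ is elliptic if there are $N_0,N_1,N_2\in C^2[0,\tau]$
such that:
\begin{enumerate}
\item[(a)] $\dot N_0(0)=\dot N_0(\tau)=0$ and $\int N_0\,\LL N_0\dt<0$;
\item[(b)] $\dot N_1(0)=N_1(\tau)=0$ and $N_2(0)=\dot N_2(\tau)=0$;
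\item[(c)] $N_j>0$ and $\LL N_j>0$ on $(0,\tau)$, for $j=1,2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n_1,n_2$ be the solutions for which $(n_j,\rho\dot n_j)$ starts at
$(1,0)$ and $(0,1)$ respectively. By (b),
\[
\int_0^tn_j\,\LL N_j\dt=\rho\,(N_j\dot n_j-n_j\dot N_j)(t)\qquad(j=1,2).
\]
At a first zero of $n_j$ in $(0,\tau]$ the left side would be positive
and the right side would not. So $n_1,n_2>0$ on $(0,\tau]$. Taking $j=2$
and $t=\tau$ we then get $\dot n_2(\tau)>0$. From (a) and
\[
\int N_0\,\LL N_0\dt
=\int\rho\Bigl(\dot N_0-\frac{\dot n_1}{n_1}N_0\Bigr)^2\dt
+\frac{\rho\dot n_1N_0^2}{n_1}(\tau)
\]
we get $\dot n_1(\tau)<0$. Let $P$ be the fundamental matrix at time
$\tau$ and $Z=\mathrm{diag}(1,-1)$. The coefficients are symmetric about
$\tau$, so the fundamental matrix at time $2\tau$ is $ZP^{-1}ZP$. Half
its trace is $P_{11}P_{22}+P_{12}P_{21}$. The first product is positive,
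the second is negative, and their difference is $\det P=1$. Hence their
sum lies in $(-1,1)$.
\end{proof}

Along a planar solution the linearization of \eqref{eq:hill} splits into
a horizontal and a vertical part. The latter is $\VV z=0$, where
$\VV z=-\ddot z-(1+W)z$. As in \cite{F}, we test it on the horizontal
coordinates.

\begin{propo}\label{propo:vertical}
The operator $\VV$ is elliptic.
\end{propo}
\begin{proof}
By \eqref{eq:sys},
\begin{equation}\label{eq:Vxy}
\VV x=2p=2(\beta-2)x,\qquad \VV y=2u-y=(2\alpha-1)y .
\end{equation}
By \ref{lem:signs} we can apply \ref{lem:sturm} with $N_0=1$, $N_1=x$ and
$N_2=y$.
\end{proof}

\begin{propo}\label{propo:planar}
Among the loops $(\zeta,z)$ with $\zeta\in\Lambda^G$ and
$z(t+T/2)=-z(t)$, the action is minimal only at $(\pm q,0)$.
\end{propo}
\begin{proof}
By \eqref{eq:tangent}, the action of $(\zeta,z)$ exceeds that of $(q,0)$
by at least
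\[
2Q_W(\zeta)+\frac12\int_0^T\bigl(\dot z^2-(1+W)z^2\bigr)\dt .
\]
In view of \ref{propo:unique} it is enough to show that the last integral
is positive for $z\neq0$. Since $W$ is even, we may treat even and odd
$z$ separately, and work on $[0,\tau]$. In the first case $z(\tau)=0$ and
we put $N=x$; in the second $z(0)=0$ and we put $N=y$. As in
\ref{lem:picone},
\[
\int\bigl(\dot z^2-(1+W)z^2\bigr)\dt
=\int\Bigl[\Bigl(\dot z-\frac{\dot N}Nz\Bigr)^2+\frac{\VV N}Nz^2\Bigr]\dt,
\]
which is positive by \eqref{eq:Vxy}.
\end{proof}

\section{The normal variation}\label{sec:normal}

The horizontal part of the linearized equation is $\K\zeta=0$, where
\[
\K\zeta=\ddot\zeta-2i\dot\zeta-\Omega''\zeta,\qquad
\Omega''\zeta=3\xi-W\zeta+3Wr^{-2}\sca q\zeta\,q .
\]
Note that $\K\dot q=0$ and $\operatorname{tr}\Omega''=3+W$. Define
$\kappa=\kappa_1+i\kappa_2$ by
\begin{equation}\label{eq:kappa}
\kappa\dot q=\ddot q-i\dot q=\nabla\Omega+i\dot q ,
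\end{equation}
so that $\kappa_1=\dot V/V$, and put
\[
\M N=-\ddot N+2\kappa_1\dot N+(1+W-2|\kappa|^2)N .
\]
Then $V^{-2}\M$ is an operator of the kind considered in section
\ref{sec:vertical}, with $\rho=V^{-2}$. To a vector field $\zeta$ along
$q$ we attach its normal part and the corresponding variation of the
energy:
\[
N=\sca\zeta{i\dot q},\qquad
\EE=\sca{\dot q}{\dot\zeta}-\sca{\nabla\Omega}\zeta .
\]

\begin{lemma}\label{lem:reduce}
For every $\zeta=(f+ig)\dot q$ of class $C^2$, with $f$ and $g$ real,
\[
\EE=V^2(\dot f-2\kappa_2g),\qquad
\sca{\K\zeta}{\dot q}=\dot\EE,\qquad
\sca{\K\zeta}{i\dot q}=2\kappa_2\EE-\M N .
\]
\end{lemma}
\begin{proof}
The first identity follows from $\ddot q=(\kappa+i)\dot q$ and
$\nabla\Omega=(\kappa-i)\dot q$. The second follows by differentiating
the definition of $\EE$. For the third put $\gamma=f+ig$. Since
$\K\dot q=0$,
\[
\K\zeta=(\ddot\gamma+2\kappa\dot\gamma)\dot q
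-g\bigl(\Omega''(i\dot q)-i\,\Omega''\dot q\bigr),
\]
and therefore
\[
\sca{\K\zeta}{i\dot q}=\ddt(V^2\dot g)+2\kappa_2V^2\dot f
-g\bigl((3+W)V^2-2\sca{\Omega''\dot q}{\dot q}\bigr).
\]
Here $V^2g=N$, $V^2\dot g=\dot N-2\kappa_1N$ and
$V^2\dot f=\EE+2\kappa_2N$. Differentiating
$\sca{\nabla\Omega}{\dot q}=\kappa_1V^2$ gives
$\sca{\Omega''\dot q}{\dot q}
=V^2(\dot\kappa_1+2\kappa_1^2+1-|\kappa|^2)$.
Substitution gives the claim.
\end{proof}

Thus $\zeta\mapsto N$ sends the three-dimensional space of solutions of
$\K\zeta=0$ with $\EE=0$ to $\ker\M$, and its kernel is $\R\dot q$. It
identifies the linearized planar return map with the shift by $T$ on
$\ker\M$, and its square root $\zeta\mapsto-\zeta(\cdot+T/2)$ with the
shift by $2\tau$. We now produce the three functions required by
\ref{lem:sturm}.

\begin{lemma}\label{lem:N1}
$\M x>0$ on $(0,\tau)$.
\end{lemma}
\begin{proof}
By \eqref{eq:kappa}, $\kappa\dot q=-(ax+iby)$ with $a=W+\beta-3>-1$ and
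$b=W+\alpha=a+3-\delta>0$. Hence
\[
V^2\kappa_1=(\alpha a-\beta b)xy,\qquad V^2|\kappa|^2=a^2x^2+b^2y^2 .
\]
Also $\dot x=-\alpha y$ and $-\ddot x+(1+W)x=(2a+4)x$. So
\[
\frac{V^2}{2x}\,\M x
=x^2\bigl[2\beta^2+a(\beta^2-a)\bigr]
+y^2\bigl[2\alpha^2+b(\alpha\beta-b)\bigr].
\]
Put $\mu=\delta(\beta-2)y^2/r^2\ge0$. Since
$J=\alpha r^2+\delta x^2=\beta r^2-\delta y^2$, inequality
\ref{lem:ineq}(i) gives
\[
y^2(\alpha\beta-b)\ge-\mu x^2,\qquad \beta^2-a-\mu\ge\beta+3>0 .
\]
By the first of these,
\[
\frac{V^2}{2x^3}\,\M x\ge2\beta^2+a(\beta^2-a-\mu)-(3-\delta)\mu .
\]
By the second, the middle term is non-negative if $a\ge0$, and at least
$-(\beta^2+1)$ if $-1<a<0$. As $\delta(3-\delta)\le\frac94$, the right
side is at least $\beta^2-1-\frac94(\beta-2)>0$.
\end{proof}

The second function is the normal part of a translation along the
$y$-axis, with a correcting factor.

\begin{lemma}\label{lem:N2}
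Let $h=WD/(\alpha J)$ and $N_2=u\exp\int_0^th$. Then
$N_2(0)=\dot N_2(\tau)=0$, and on $(0,\tau)$
\[
\M N_2=\frac{WV^2}{\alpha^2J^2}
\bigl[\alpha J-Wr^2+(3-2\delta)x^2\bigr]N_2>0 .
\]
\end{lemma}
\begin{proof}
The boundary conditions hold because $u(0)=\dot u(\tau)=h(\tau)=0$. The
constant field $\zeta=-i$ has $N=u$, $\EE=-Wy$ and
$\K\zeta=-iW+3Wyq/r^2$. Since $\sca q{i\dot q}=-J$, lemma
\ref{lem:reduce} gives
\[
\frac{\M u}u=\frac W\alpha\Bigl(\frac{3J}{r^2}-\alpha-2\kappa_2\Bigr).
\]
Furthermore
\begin{gather*}
\frac{\M N_2}{N_2}=\frac{\M u}u-\dot h-h^2
+2h\Bigl(\kappa_1-\frac{\dot u}u\Bigr),\\
\dot h=\frac W{\alpha J}\Bigl[\dot D-D\Bigl(\frac{3D}{r^2}
+\frac{\dot u}u-\frac vy+\frac{\dot J}J\Bigr)\Bigr].
\end{gather*}
Put $R=\alpha J\,\M N_2/(WN_2)$. Using $D^2+J^2=r^2V^2$ we obtain
\[
R=3V^2-\Bigl(\alpha J+\frac{Dv}y\Bigr)
+\bigl(2\kappa_1D-2\kappa_2J-\dot D\bigr)
-\frac{D\dot u}u+\frac{D\dot J}J-\frac{WD^2}{\alpha J}.
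\]
The first parenthesis is $\alpha J+\delta\beta x^2=V^2$. The scalar
product of \eqref{eq:kappa} with $q$ reads
$\kappa_1D-\kappa_2J=3x^2-Wr^2-J$, so by \eqref{eq:der} the second
parenthesis is $3x^2-Wr^2-V^2$. Hence
\[
R=V^2+3x^2-Wr^2-\frac{\delta x^2}\alpha(W-3+2\beta)
-\frac{(3-2\delta)\delta x^2y^2}J-\frac{WD^2}{\alpha J}.
\]
As $\alpha r^2+\delta x^2=J$, the terms containing $W$ add up to
$-Wr^2V^2/(\alpha J)$. The other terms, apart from the first, add up to
\[
\frac{(3-2\delta)x^2}{\alpha J}\,(\beta J-\alpha\delta y^2)
=\frac{(3-2\delta)x^2V^2}{\alpha J}.
\]
This proves the formula. The bracket in it is positive, because
$\delta<\frac32$ and $Wr^2\le(\beta-2)J<\alpha J$.
\end{proof}

The last function is, up to sign, the normal part of the dilation
$\zeta=q$.

\begin{lemma}\label{lem:N0}
We have $\dot J(0)=\dot J(\tau)=0$ and $\int V^{-2}J\,\M J\dt<0$.
\end{lemma}
\begin{proof}
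The first claim follows from \eqref{eq:der}. Put
\[
U=\int Wr^2\dt,\qquad X=\int x^2\dt,\qquad
S=\int xp\dt=\int(\beta-2)x^2\dt .
\]
For $\zeta=q$ we have $\K q=-3Wq$, $N=-J$ and $\EE=V^2-3x^2+Wr^2$, while
$f=D/V^2$ vanishes at $0$ and $\tau$. By \ref{lem:reduce},
$-3Wr^2=f\dot\EE+g(2\kappa_2\EE-\M N)$. An integration by parts gives
\[
\int V^{-2}J\,\M J\dt=3U-\int V^{-2}\EE^2\dt .
\]
Now $\int J=2\int xv=2S+4X$ and $\int\dot D=0$. So \eqref{eq:der} yields
$\int V^2=U+5X+4S$, and then $\int\EE=2U+2X+4S$. For every real $s$ we
have $V^{-2}\EE^2\ge2s\EE-s^2V^2$. Taking $s=1$ and $s=\frac45$,
\[
\int V^{-2}J\,\M J\dt\le
\min\Bigl\{X-4S,\ \frac{11U-96S}{25}\Bigr\}.
\]
If $\beta>\frac94$ everywhere, then $X-4S<0$. Otherwise $\beta\le3$
everywhere by \ref{lem:ineq}(ii), and \ref{lem:ineq}(iii) gives
\[
U\le2\int Wy^2\dt=-2\int y\dot p\dt=2\int\beta xp\dt\le6S ,
\]
so that $11U-96S<0$.
\end{proof}

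From \ref{lem:sturm}, with $N_0=J$, $N_1=x$ and $N_2$ as in \ref{lem:N2},
we obtain:

\begin{propo}\label{propo:normal}
The operator $V^{-2}\M$ is elliptic.
\end{propo}

\begin{proof}[Proof of theorem \ref{theo:1}]
By \ref{lem:arcs} and \ref{propo:unique}, the retrograde orbits form one
analytic family, parametrized by $T\in(0,2\pi)$. The derivative
$\zeta=\partial q/\partial T$ solves $\K\zeta=0$ with $\EE=dE/dT$, and
differentiation of \eqref{eq:sym} gives
\[
-\zeta(t+T/2)=\zeta(t)-\tfrac12\dot q(t).
\]
Suppose that $dE/dT=0$. Then $N$ is a $2\tau$-periodic solution of
$\M N=0$, so $N=0$ by \ref{propo:normal}. Hence $\zeta\in\R\dot q$, which
contradicts the last identity. Therefore $dE/dT$ never vanishes, and by
\ref{lem:range} $E$ is an increasing analytic diffeomorphism of
$(0,2\pi)$ onto $\R$. The minimizing property is \ref{propo:planar}.
\end{proof}

\section{Proof of theorem \ref{theo:2}}\label{sec:main}

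The first part follows from \ref{propo:vertical} and \ref{propo:normal}:
both blocks of the linearized return map are squares of matrices
conjugate to rotations by angles in $(0,\pi)$.

For the second part we use Moser's twist theorem in the following form
\cite[\S\S23, 32--34]{SM}. Let an analytic area-preserving map have a
fixed point with multiplier $\lambda$, where $|\lambda|=1$ and
$\lambda^j\ne1$ for $1\le j\le4$. In a suitable symplectic coordinate
$w\in\CC$ it reads
\[
w\mapsto\lambda e^{ibI}w+O(|w|^4),\qquad I=|w|^2/2 .
\]
We call $b$ the \emph{twist}. If $b\neq0$, then for each small $R>0$ the
map, and every area-preserving analytic map close enough to it, has an
invariant curve which goes around the annulus $R<|w|<2R$. Applied to the
return maps on a given energy level and on the neighbouring ones, this
gives orbital stability. We shall compute the twist at the two ends of
the family, where the return map is close to the identity.

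\begin{lemma}\label{lem:nearid}
Let $\Phi_\varepsilon$ be area-preserving maps and $F_\varepsilon$ be
functions near $0\in\R^2$, both analytic in $(\varepsilon,w)$. Assume
that $0$ is a critical point of every $F_\varepsilon$, with definite
Hessian, and let
$\mathrm{const}+\nu_\varepsilon I+\frac12b_\varepsilon I^2+\dots$ be the
Birkhoff normal form of $F_\varepsilon$. Assume that $\Phi_\varepsilon$
differs from the time-$\varepsilon$ map of $F_\varepsilon$ by
$O(\varepsilon^{k+1})$, with $k\ge1$. Then, for small $\varepsilon>0$,
$\Phi_\varepsilon$ has exactly one fixed point in a fixed neighbourhood
of $0$, and this point is $O(\varepsilon^k)$. Up to sign, its rotation
angle and its twist are $\varepsilon\nu_\varepsilon+O(\varepsilon^{k+1})$
and $\varepsilon b_\varepsilon+O(\varepsilon^{k+1})$.
\end{lemma}
\begin{proof}
The fixed point is given by the implicit function theorem applied to
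$(\Phi_\varepsilon-\mathrm{id})/\varepsilon$. Moving it to the origin
changes the derivatives of $\Phi_\varepsilon$ by $O(\varepsilon^{k+1})$.
The $3$-jets of area-preserving maps fixing $0$ form a Lie group, whose
Lie algebra consists of the Hamiltonians with terms of degree $2$, $3$
and $4$. Taking the logarithm near the identity, we see that the $3$-jet
of $\Phi_\varepsilon$ is that of the time-$\varepsilon$ map of a
Hamiltonian whose $4$-jet is $O(\varepsilon^k)$-close to that of
$F_\varepsilon$. The coefficients $\nu$ and $b$ are smooth functions of a
$4$-jet with definite quadratic part.
\end{proof}

Both applications have the same form. After a rescaling we have
symplectic coordinates $(L,\ell,w)$, where $\ell$ is an angle which
advances with non-zero speed. We solve the energy relation for $L$. Then
$-L$ is the Hamiltonian for $w$ with $\ell$ as time, and the return map is
its flow from $\ell=0$ to $\ell=2\pi$.

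The fixed point of \ref{lem:nearid} will give a periodic solution which
is $C^1$-close to a circle or an ellipse, centred at the origin and run
once counterclockwise. Its images $\overline{q(-t)}$ and $-q(t)$ also
close up after one turn, with $w$ small. By the uniqueness in
\ref{lem:nearid} they are time-shifts of it. If $t=0$ is its only
crossing of the positive $x$-axis, \eqref{eq:sym} follows. So it is a
retrograde orbit, and by theorem \ref{theo:1} it is $q_E$.

\begin{lemma}\label{lem:low}
As $E\to-\infty$ the planar multiplier of $q_E$ tends to $1$, and the
twist is eventually non-zero.
\end{lemma}
\begin{proof}
Let $\varepsilon=(-2E)^{-3/2}$, and measure lengths in units of
$\varepsilon^{2/3}$ and time in units of $\varepsilon$. With $\Pi$ the
momentum, the Hamiltonian and the energy level become
\[
\tfrac12|\Pi|^2-r^{-1}+\varepsilon\,q\wedge\Pi
+\varepsilon^2\bigl(\tfrac12y^2-x^2\bigr)=-\tfrac12 .
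\]
Use Poincar\'e's variables near the counterclockwise circular Kepler
orbit: $L^2$ is the semi-major axis, $\ell$ is the mean longitude, and
$I=|w|^2/2=L-q\wedge\Pi$. A symplectic change of variables,
$O(\varepsilon^2)$-close to the identity, replaces $\frac12y^2-x^2$ by
its mean $\Theta(L,w)$ over $\ell$, which is even in $w$. The level
becomes
\[
-\frac1{2L^2}+\varepsilon(L-I)+\varepsilon^2\Theta(L,w)
+O(\varepsilon^3)=-\frac12 .
\]
Hence $L=1+\varepsilon F_\varepsilon+O(\varepsilon^3)$, where
\[
F_\varepsilon=I-1+\varepsilon
\bigl[\tfrac32(1-I)^2+(1-I)-\Theta(1,w)\bigr].
\]
Up to $O(\varepsilon^2)$, the normal form of $F_\varepsilon$ is its mean
over $\arg w$, that is, over the direction of the pericentre. On a Kepler
ellipse with $L=1$ the time average of $r^2$ is $1+\frac32e^2$, where the
eccentricity is given by $e^2=1-(1-I)^2$. So the mean of $-\Theta(1,w)$
is $\frac14(1+\frac32e^2)=\frac58-\frac38(1-I)^2$. The coefficient of
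$I^2$ in the normal form is therefore
$\frac98\varepsilon+O(\varepsilon^2)$. Now apply \ref{lem:nearid} to
$-2\pi F_\varepsilon$, with $k=2$.
\end{proof}

\begin{lemma}\label{lem:high}
As $E\to+\infty$ the planar multiplier of $q_E$ tends to $1$, the twist
is eventually non-zero, and $q_E(t)/\sqrt{2E}\to\cos t+2i\sin t$.
\end{lemma}
\begin{proof}
Let $\varepsilon^2=(2E)^{-3/2}$ and measure lengths in units of
$\sqrt{2E}$. With the Lagrangian written as in \eqref{eq:Q}, the momenta
conjugate to $x$ and $y$ are $\dot x$ and $p$, and the energy level is
\[
\tfrac12\bigl(\dot x^2+(x+2p)^2\bigr)-\tfrac32p^2-\varepsilon^2r^{-1}
=\tfrac12 .
\]
The equations
\[
x+2p=\sqrt{2L}\cos\ell,\qquad \dot x=-\sqrt{2L}\sin\ell,\qquad
Y=y+2\dot x
\]
define canonical pairs $(\ell,L)$ and $(Y,p)$. Put $p=\varepsilon\Pi$.
Then
\[
L=\tfrac12+\varepsilon^2\Bigl[\tfrac32\Pi^2
+\bigl(\cos^2\ell+(Y+2\sin\ell)^2\bigr)^{-1/2}\Bigr]+O(\varepsilon^3),
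\]
and the Hamiltonian for $(Y,\Pi)$ is $-L/\varepsilon$. So the return map
is $O(\varepsilon^2)$-close to the time-$\varepsilon$ map of $-2\pi F$,
where $F$ is the mean of the bracket over $\ell$:
\[
F=\tfrac32\Pi^2+U_0+U_2Y^2+U_4Y^4+O(Y^6).
\]
If $U_2>0$, the coefficient of $I^2$ in the normal form of $F$ is a
positive multiple of $U_4$. By \ref{lem:nearid} with $k=1$, it is
therefore enough to show that $U_2$ and $U_4$ are positive.

On the ellipse $\cos\ell+2i\sin\ell$, let $\psi/2$ be the angle from the
$y$-axis. For even $n$, $U_n$ is the mean over $\ell$ of
$r^{-n-1}P_n(\cos\frac\psi2)$, where $P_n$ is the Legendre polynomial. We
have $|d\ell|=\frac14r^2|d\psi|$ and
$r^{-2}=\frac9{16}|1-e^{i\psi}/3|^2$, while
\[
4P_2=1+3\cos\psi,\qquad 64P_4=9+20\cos\psi+35\cos2\psi .
\]
Write $(1-s/3)^{(n-1)/2}=\sum_jg_js^j$. The mean over $\psi$ of
$|1-e^{i\psi}/3|^{n-1}\cos m\psi$ is $c_m=\sum_jg_jg_{j+m}$.

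For $n=2$ we have $g_0=1$, $g_1=-\frac16$ and $g_j<0$ for $j\ge1$. So
$c_0>1$ and $c_1>-\frac16$, and $U_2$ is a positive multiple of
$c_0+3c_1>0$.

For $n=4$ the coefficients are $1,-\frac12,\frac1{24},\frac1{432},\dots$,
with $g_j>0$ for $j\ge2$. So $c_0>\frac54$, $c_1>-\frac{25}{48}$ and
$c_2>0$, and $U_4$ is a positive multiple of
$9c_0+20c_1+35c_2>\frac{45}4-\frac{125}{12}>0$.
\end{proof}

We can now conclude. The section $y=0$ is transverse to $q_E$ at $t=0$,
so the planar return maps form an analytic family. By \ref{propo:normal}
their linear parts are squares of matrices with simple non-real
eigenvalues, which depend analytically on $E$. Hence a linear symplectic
change of coordinates, analytic in $E\in\R$, turns them into
multiplication by $\lambda(E)$, where $\lambda$ is analytic,
$|\lambda|=1$ and $\lambda\ne1$.

To compute the twist $b$ one removes the quadratic terms and reads off the
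coefficient of $w^2\bar w$. Up to powers of $\lambda$, the only divisors
are $\lambda-1$ and $\lambda^3-1$. So for some $m\ge1$ the function
$(\lambda^{12}-1)^m\,b$ extends analytically to all of $\R$, and vanishes
wherever $\lambda^{12}=1$. By \ref{lem:low} and \ref{lem:high} it is
non-zero for large $|E|$, and thus it has finitely many zeros. At every
other energy the twist theorem applies. The size of the distant orbits is
given by \ref{lem:high}. \qed

\section{Remarks}\label{sec:remarks}

\begin{remark}
We have not located the exceptional energies in theorem \ref{theo:2}, and
we do not expect the set of them to be empty. Numerically the family
passes through resonances of order three \cite{H6}, at which an elliptic
fixed point is in general unstable. In space only linear stability is
claimed.
\end{remark}

\begin{remark}
Uniqueness has been proved among orbits with the symmetry \eqref{eq:sym}.
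We do not know whether every simple periodic orbit which encircles the
planet in the retrograde sense has this symmetry. By theorem
\ref{theo:2}, however, no family of nearby period branches off from
family $f$, whether planar or spatial, symmetric or not. The direct
family behaves differently: numerically it loses stability at a
symmetry-breaking bifurcation \cite{H5}.
\end{remark}

\begin{remark}
On compact sets of phase space, Hill's problem is the limit of the
rescaled circular restricted three-body problem as the mass of the planet
tends to zero \cite[\S5.8]{FvK}. The conditions $\lambda^{12}\ne1$ and
$b\ne0$ are open. Hence, for each non-exceptional $E$, the orbit $q_E$
continues to an orbitally stable periodic orbit of the planar restricted
problem, for all sufficiently small masses of the planet.
\end{remark}

\end{document}
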